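\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\RH}{RH}

\begin{document}

\title{Monodromy manifolds of the \MakeLowercase{$q$}-difference and elliptic Painlev\'e equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Discrete Painlev\'e equations, Riemann--Hilbert correspondence, Sakai surfaces, del Pezzo surfaces, Oka manifolds}
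\subjclass[2020]{34M55, 39A13, 14J26, 32J05, 32Q56}

\begin{abstract}
We construct a Riemann--Hilbert correspondence for all $q$-difference and elliptic Painlev\'e equations. For a $q$-Painlev\'e equation with $|q|\neq1$ and arbitrary parameters, the space of initial conditions is biholomorphic to the complement of the elliptic curve $\C^*/q^{\Z}$ in a weak del Pezzo surface. This surface is given explicitly by the root variables modulo $q$, and the biholomorphism integrates the equation. For $q$-P$(E_7^{(1)}/A_1^{(1)})$ it is a double plane branched along a quartic. For the elliptic equation the target is again an elliptic Sakai surface, with the nome and the step exchanged. As applications we obtain a modular symmetry of the spaces of initial conditions and show that the complement of a smooth plane cubic is an Oka manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the transcendental half of the isomonodromy method for discrete Painlev\'e equations. To compute the gap probabilities of the $q$-Racah ensemble, Dzhamay and Knizel \cite{DK} identified a moduli space of $q$-connections with the space of initial conditions of the equation $q$-P$(E_7^{(1)}/A_1^{(1)})$. Identifications of this kind are algebraic. To solve the equation one needs a second step, the \emph{Riemann--Hilbert correspondence}. This is a biholomorphic map from the space of initial conditions onto a different algebraic surface, the \emph{monodromy manifold}, whose coordinates are constants of motion.

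Our goal is to construct this map and to determine its target for every multiplicative and elliptic type in Sakai's classification \cite{Sak}.

\subsection{Monodromy manifolds}

For the differential Painlev\'e equations the monodromy manifolds are affine cubic surfaces \cite{PS}. The additive difference equations have differential Lax pairs, so the classical theory applies to them; see \cite{Boa,MNR}. The problem of finding the monodromy manifolds of the $q$-difference and elliptic equations is posed in \cite{MNR}, and del Pezzo surfaces were proposed as candidates in \cite{CMR}.

The known multiplicative cases come from Birkhoff's connection matrix of a particular Lax pair. The monodromy data of $q$-P$_{\mathrm{VI}}$ were studied by Ohyama, Ramis and Sauloy \cite{ORS}. Joshi and Roffelsen showed that, under non-resonance conditions, they form an affine Segre surface \cite{JR2}, and they also treated $q$-P$_{\mathrm{IV}}$ \cite{JR1}. In the elliptic case, Rains \cite{Rai} observed that the monodromy of a $p$-elliptic $q$-difference equation is a $q$-elliptic $p$-difference equation. Abasheva and D\'eev \cite{AD} replaced the anticanonical curve of a nine-point blowup of $\PP^2$ by a different elliptic curve. They use Arnold's linearization theorem, which requires a Diophantine condition. The elliptic case of Theorem~\ref{thm:main} removes this condition.

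\subsection{Sakai surfaces and their second compactification}

Let $X$ be a smooth projective rational surface and $D$ an anticanonical curve whose class $\delta$ is orthogonal to every component of $D$. We call $X$ a \emph{Sakai surface}
\begin{itemize}
\item of \emph{multiplicative type} if $D$ is a cycle of $d$ rational curves, $1\le d\le 9$ (a nodal curve if $d=1$); we then put $p=1$;
\item of \emph{elliptic type} if $D=\C^*/p^{\Z}$ with $0<|p|<1$; we then put $d=0$.
\end{itemize}
The \emph{space of initial conditions} is $U=X\setminus D$. We say that $X$ is \emph{unnodal} if $U$ contains no compact curve. Let $\omega$ be a two-form with simple poles along $D$, normalized by $2\pi i\Res\omega=\pm dx/x$ in a multiplicative coordinate $x$ on $D$. Put
\[
\Pi(c)=\exp\int_c\omega,\qquad c\in H_2(U,\Z).
\]
Let $Q\subset\Pic X$ be the lattice orthogonal to the components of $D$. Then $\Pi$ induces Sakai's period map $\chi:Q\to\C^*/p^{\Z}$. Its values on a basis are the \emph{root variables}, and a representative $q\in\C^*$ of $\chi(\delta)$ is the \emph{step}.

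\begin{assumption}
We have $0<|q|<1$, and $q$ has infinite order modulo $p^{\Z}$.
\end{assumption}

Changing the sign of $\omega$ inverts $q$. So the assumption only excludes $|q|=1$ in the multiplicative case and torsion steps in the elliptic case.

A \emph{family} is a proper holomorphic submersion $\mathcal X\to S$ over a connected manifold, with a relative normal crossing divisor $\mathcal D$ and a relative form $\omega$, whose fibers are Sakai surfaces with the same $d,p,q$. We write $\mathcal U=\mathcal X\setminus\mathcal D$, and $\|\sigma\|$ for a smooth Hermitian norm of the section defining $D$.

\begin{theorem}\label{thm:main}
The complex manifold $U$ embeds canonically in a smooth projective rational surface $Y$ with the following properties.
\begin{enumerate}[(i)]
\item The complement $Y\setminus U$ is a smooth curve $E\cong\C^*/q^{\Z}$ with $E^2=d$, and $\omega$ has a simple pole along $E$. In particular, $E$ is anticanonical.
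\item The period map $\chi_Y:E^\perp\to\Pic^0E=\C^*/q^{\Z}$ is induced by $\Pi$. In the multiplicative case $Y$ is a weak del Pezzo surface of degree $d$, $E^\perp\cong Q/\Z\delta$, and $\chi_Y=\chi \bmod q^{\Z}$. In the elliptic case $Y$ is an elliptic Sakai surface with step $p^{-1}$.
\item In the multiplicative case, the regular functions on $Y\setminus E$ are exactly the holomorphic functions $F$ on $U$ that satisfy $\log|F|\le C(1+\log^2\|\sigma\|)$ for some $C$.
\item For a family $\mathcal X\to S$ the surfaces $Y_s$ form a holomorphic family. Every isomorphism $(X,D,\omega)\to(X',D',\omega')$ extends from $U$ to an isomorphism $Y\to Y'$.
\end{enumerate}
\end{theorem}

The embedding $U\to Y$ is transcendental: as an open subset of $X$, the surface $U$ has no nonconstant regular functions. For unnodal $X$ the ten multiplicative types give the ten types of del Pezzo surfaces. In the following table $f_k$ denotes a polynomial of degree at most $k$.
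\[
\begin{array}{c|l|l}
d&\text{symmetry type}&\text{monodromy manifold }Y\setminus E\\ \hline
1&E_8^{(1)}&y^2=x^3+f_4(w)x+f_6(w)\\
2&E_7^{(1)}&y^2=f_4(x_1,x_2)\\
3&E_6^{(1)}&\text{a cubic surface in }\C^3\\
4&D_5^{(1)}&\text{an intersection of two quadrics in }\C^4\\
5,6,7&A_4^{(1)},\ (A_2+A_1)^{(1)},\ (A_1+A_1)^{(1)}&(\PP^2\text{ blown up at }9-d\text{ points})\setminus E\\
8&A_1^{(1)},\ \alpha^2=-8&(\PP^2\text{ blown up at one point})\setminus E\\
8&A_1^{(1)},\ \alpha^2=-2\ \ (\text{the \emph{quadric type}})&(\PP^1\times\PP^1)\setminus E\\
9&A_0^{(1)}&\PP^2\setminus E
\end{array}
\]

\subsection{The Riemann--Hilbert correspondence}

\begin{definition}
A family is \emph{marked} if we are given locally constant classes $\alpha_1,\dots,\alpha_r$ that together with $\delta$ form a basis of $Q$, and holomorphic functions $a_i:S\to\C^*$ with $a_i\equiv\chi(\alpha_i)\bmod p^{\Z}$. A \emph{translation} is an isomorphism $\Phi:(X_s,D_s,\omega_s)\to(X_{s'},D_{s'},\omega_{s'})$ such that, for some integers $n_i$,
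\[
\Phi_*\alpha_i=\alpha_i-n_i\delta,\qquad a_i(s')=q^{n_i}a_i(s).
\]
\end{definition}

Sakai's families are marked, and each step of a discrete Painlev\'e equation is a translation \cite{Sak,KNY}.

\begin{theorem}\label{thm:RH}
Let $\mathcal X\to S$ be a marked family with $d\le8$, not of the quadric type, and let $s_0\in S$. There exist
\begin{itemize}
\item an open set $S'\ni s_0$ that contains all unnodal parameters and is stable under translations,
\item a smooth projective family $\mathcal M\to E^r$ of blowups of $\PP^2$ at $9-d$ points of the cubic $E=\C^*/q^{\Z}$, given explicitly in Section~\ref{sub:model-family}, and
\item a holomorphic map $\RH:\mathcal U|_{S'}\to\mathcal M$ covering $s\mapsto a(s)=(a_i(s)\bmod q^{\Z})_{i=1}^r$,
\end{itemize}
such that $\RH$ maps each $U_s$ biholomorphically onto $M_{a(s)}\setminus E$ and $\RH\circ\Phi=\RH$ for every translation $\Phi$.
\end{theorem}

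Thus the rational functions on $\mathcal M$ form a complete system of meromorphic first integrals. For an equation with independent variable $t\mapsto qt$, the solutions with values in $\mathcal U|_{S'}$ are exactly $\RH_t^{-1}(m(t))$ with $m(qt)=m(t)$. The quadric type is covered by Remark~\ref{rem:quadric}, and for $d=9$ there are no nontrivial translations. The equation of \cite{DK} is worked out in Section~\ref{sub:E7}.

Since $Y$ depends on $q$ only through the curve $E$, Theorem~\ref{thm:main} has two further consequences.

\begin{corollary}\label{cor:modular}
Let $X$ and $X'$ be unnodal Sakai surfaces of the same multiplicative type, with steps and root variables
\[
q=e^{2\pi i\tau},\quad a_j=e^{2\pi i x_j},\qquad
q'=e^{2\pi i\frac{k\tau+l}{m\tau+n}},\quad a_j'=e^{2\pi i\frac{x_j}{m\tau+n}},\qquad
\begin{bmatrix}k&l\\ m&n\end{bmatrix}\in SL_2(\Z).
\]
Then $U$ and $U'$ are biholomorphic.
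\end{corollary}

\begin{corollary}\label{cor:oka}
The complement of any smooth anticanonical curve in any del Pezzo surface is biholomorphic to the space of initial conditions of an unnodal multiplicative Sakai surface, and it is an Oka manifold.
\end{corollary}

A manifold is \emph{Oka} if every holomorphic map to it from a neighborhood of a compact convex set in $\C^n$ is a uniform limit on that set of entire maps. The complement of a smooth plane cubic is dominable by $\C^2$ \cite{BL}, and whether it is Oka was asked in \cite{FL}.

The proof of Theorem~\ref{thm:main} uses no Lax pair. We show that a punctured neighborhood of $D$ is asymptotic to a punctured line bundle of degree $d$ over $E$, and then we fill in the zero section. In the multiplicative case the model is the one that appears in parabolic Inoue surfaces \cite{Ino}, and the growth rate $\log^2\|\sigma\|$ goes back to Ueda \cite{Ued} and Koike \cite{Koi}, who used it to prove pseudoconvexity at infinity. Compactifying an end from its asymptotics follows the ideas of \cite{HHN,HSVZ}. A non-holomorphic relation between del Pezzo surfaces and rational elliptic surfaces, by hyperk\"ahler rotation, was found in \cite{CJL}.

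The map $\RH$ is obtained by solving a $\bar\partial$-problem, and we have no closed formula for it. In Section~\ref{sub:birkhoff} we prove that the holomorphic monodromy invariants of any Lax pair of Birkhoff type are regular functions on $Y\setminus E$. We do not claim that they always generate its coordinate ring.

\section{The End of the Space of Initial Conditions}

\subsection{The Period Map}\label{sub:period}

We recall some standard facts \cite{Sak,Fri}. Let $Z$ be a smooth projective rational surface, and let $\omega$ have simple poles along an anticanonical curve $C$ that is smooth or a cycle. Let $C^\perp\subset\Pic Z=H_2(Z,\Z)$ be the lattice orthogonal to all components of $C$. There is an exact sequence
\begin{equation}\label{eq:exact}
0\to H^1(C,\Z)\to H_2(Z\setminus C,\Z)\to C^\perp\to0.
\end{equation}
The map onto $C^\perp$ preserves intersection numbers. Its kernel consists of the tubes over loops in the smooth part of $C$, and the integral of $\omega$ over a tube equals the integral of $2\pi i\Res\omega$ over the loop. Modulo these periods, the integral of $\omega$ over a lift of $\lambda\in C^\perp$ is the Abel--Jacobi image of $\lambda|_C\in\Pic^0C$ with respect to $2\pi i\Res\omega$. This fixes our sign convention for residues.

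For a Sakai surface, $\delta^\perp/\Z\delta$ is the negative definite lattice $E_8$, and the components of $D$ are linearly independent in $\Pic X$. Hence $H_1(U,\mathbb Q)=0$, and the radical of $Q$ is $\Z\delta$. By \eqref{eq:exact}, the radical $\mathcal R$ of the intersection form on $H_2(U,\Z)$ is the preimage of $\Z\delta$. As $q$ has infinite order modulo $p^{\Z}$, integration of $\omega$ gives an isomorphism
\begin{equation}\label{eq:radical}
\mathcal R\xrightarrow{\ \sim\ }2\pi i\Z+\Z\log p+\Z\log q .
\end{equation}

\subsection{The Model}

Let $N$ be the quotient of $(\C^*)^2$ by the group generated by
\[
\gamma(u,z)=(qu,\ p\,u^dz).
\]
The form $\frac{du}{u}\wedge\frac{dz}{z}$ descends to $N$. With $\ell=-\log|q|$, so does the function
\begin{equation}\label{eq:rho}
\rho=\log|z|+\frac{d}{2\ell}\log|u|\,\bigl(\log|u|+\ell\bigr)+\frac{\log|p|}{\ell}\log|u| .
\end{equation}
Put $w=1/z$ and add the curve $w=0$. The result $\overline N$ is the total space of a line bundle over $E=\C^*/q^{\Z}$. Its sections are the functions with $\vartheta(qu)=p^{-1}u^{-d}\vartheta(u)$, so it has degree $d$. The function $e^{-\rho}$ is a Hermitian norm on it. Thus $N_T=\{\rho>T\}$ is a punctured disc bundle around the zero section $E$.

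A \emph{cylinder chart} is the part of $N_T$ over a small disc in $E$, centered at the image of some $u_0\in\C^*$, with the coordinates
\[
\xi=\log(u/u_0),\qquad \zeta=\log z\in\C/2\pi i\Z .
\]
We fix finitely many such charts whose discs, even after shrinking them by a fixed factor, cover $E$. In each of them $\operatorname{Re}\zeta=\rho+O(1)$.

\subsection{Approximate Coordinates}

We now consider a family over a ball $S$ with coordinates $s$, and we shrink $S$ about its center whenever needed. All estimates are uniform in $s$. We write $J$ for the complex structure of $\mathcal U$ and $J_0$ for that of $N\times S$.

\begin{proposition}\label{prop:end}
There are a neighborhood $V$ of $\mathcal D$, constants $T,c>0$, and a diffeomorphism $\Theta:V\setminus\mathcal D\to N_T\times S$ over $S$ with the following properties.
\begin{enumerate}[(a)]
\item We have $\rho\circ\Theta\to\infty$ exactly when the point tends to $\mathcal D$. If $d\ge1$, then
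\[
\rho\circ\Theta=\frac{d}{2\ell}\log^2\|\sigma\|+O\bigl(\bigl|\log\|\sigma\|\bigr|\bigr).
\]
\item Let $\omega_0=\frac{\epsilon}{2\pi i}\frac{du}{u}\wedge\frac{dz}{z}$ for a suitable sign $\epsilon$. In each cylinder chart, $\Theta_*J-J_0$ and the relative form $\Theta_*\omega-\omega_0$ are $O(e^{-2c\sqrt\rho})$, and so is each of their derivatives.
\item If $\Theta'$ comes from other choices in the construction, then there is an automorphism $\mathsf A$ of $\overline N\times S$ such that the distance between $\Theta'$ and $\mathsf A\circ\Theta$, measured in cylinder charts, tends to zero at $\mathcal D$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates along $D$.} Take the infinite cyclic covering of a tubular neighborhood of $\mathcal D$ that unwinds the cycle in the multiplicative case and restricts to $\C^*\to D$ in the elliptic case. Let $\widetilde D$ be the preimage of $\mathcal D$, and let $\gamma$ generate the deck group.

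In the multiplicative case $\widetilde D=\sum_{n\in\Z}C_n$ is fiberwise a chain of $(-2)$-curves, numbered so that $\gamma C_n=C_{n+d}$. We put $\Delta=\sum nC_n$. In the elliptic case we put $\Delta=0$. We claim that, after replacing $\gamma$ by its inverse if necessary, there are holomorphic frames $u^0$ of $\OO(-\widetilde D)|_{\widetilde D}$ and $z^0$ of $\OO(-\Delta)|_{\widetilde D}$ with
\begin{equation}\label{eq:auto}
\gamma^*u^0=q\,u^0,\qquad \gamma^*z^0=p\,(u^0)^dz^0 .
\end{equation}

In the multiplicative case both bundles have degree zero on each $C_n$, because $(n-1)-2n+(n+1)=0$. So they have frames on the chain, unique up to units on $S$. The multiplier of $u^0$ is the class of $\OO_D(-D)$ in $\Pic^0D\cong\C^*$. It equals $q^{\pm1}$, and we choose $\gamma$ so that it is $q$. Since $\gamma^*\Delta=\Delta+d\widetilde D$, the second relation holds up to a unit on $S$. We absorb this unit by rescaling $u^0$.

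In the elliptic case let $z^0$ be a multiplicative coordinate on the fibers $\C^*$ of $\widetilde D$, with $\gamma^*z^0=pz^0$. The conormal bundle has a frame with constant multiplier, congruent to $q^{\pm1}$ modulo $p^{\Z}$. We obtain \eqref{eq:auto} by inverting both $\gamma$ and $z^0$ if necessary, and then multiplying the frame by a power of $z^0$.

\emph{Step 2: extension off $D$.} Cover $\mathcal D$ by finitely many small open sets and fix one lift of each. On each fixed lift choose a holomorphic function $u_j$ with divisor $\widetilde D$ and a meromorphic function $z_j$ with divisor $\Delta$ that induce $u^0$ and $z^0$. On the other lifts define $u_j,z_j$ by the rule \eqref{eq:auto}.

On overlaps, $u_i/u_j$ and $z_i/z_j$ are holomorphic and equal to $1$ on $\widetilde D$. Near $\widetilde D$ they have logarithms vanishing on $\widetilde D$, and these are divisible by $u_j$. With a $\gamma$-invariant partition of unity $\psi_i$, put
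\[
u=u_j\exp\sum_i\psi_i\log\frac{u_i}{u_j},\qquad z=z_j\exp\sum_i\psi_i\log\frac{z_i}{z_j}.
\]
These smooth functions do not depend on $j$, and they satisfy $\gamma^*u=qu$ and $\gamma^*z=pu^dz$ exactly. Hence $\Theta=(u,z,s)$ is a smooth map from a punctured neighborhood of $\mathcal D$ to $N\times S$.

\emph{Step 3: estimates.} We work on the finitely many fixed lifts. In the multiplicative case, $z_j/u_j^n$ restricts on $C_n$ to a function with one simple zero and one simple pole, located at the two nodes. So $(z_j/u_j^n,\,u_j)$ are fiber coordinates at the smooth points of $\widetilde D$ on $C_n$. At the node $C_n\cap C_{n+1}$ the functions $z_j/u_j^n$ and $u_j^{n+1}/z_j$ are local equations of the two branches, so they are fiber coordinates. In the elliptic case $(z_j,u_j)$ are fiber coordinates.

In all cases, therefore, $(\log u_j,\log z_j,s)$ are local holomorphic coordinates off $\widetilde D$. Their coordinate vector fields extend holomorphically across $\widetilde D$ and multiply $u_j$ by constants. It follows that the product of $u_j$ with a smooth function is $O(|u_j|)$, together with all its derivatives in these coordinates. This applies to $\log(u/u_j)$ and $\log(z/z_j)$. It also applies to
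\[
\frac{\omega}{d\log u_j\wedge d\log z_j}-\frac{\epsilon}{2\pi i},
\]
which is holomorphic and vanishes on $\widetilde D$ by the normalization of the residue. So $\Theta$ is a local diffeomorphism near $\mathcal D$. In the coordinates $(\log u,\log z,s)$, both $\Theta_*J-J_0$ and $\Theta_*\omega-\omega_0$ are $O(|u|)$ with all derivatives.

On the fixed lifts $|u|$ is comparable to $\|\sigma\|$. Moreover $\log|z|=O(|\log|u||)$ if $d\ge1$, and $\log|z|=O(1)$ if $d=0$. By \eqref{eq:rho},
\[
\rho=\frac{d}{2\ell}\log^2|u|+O\bigl(\bigl|\log|u|\bigr|\bigr)\quad(d\ge1),\qquad
\rho=\frac{\log|p|}{\ell}\log|u|+O(1)\quad(d=0).
\]
This proves (a). It also shows that $|u|\le e^{-3c\sqrt\rho}$ near $\mathcal D$ for some $c>0$.

To pass to a cylinder chart we apply $\gamma^{-n}$ with $n=O(|\log|u||)$. In logarithmic coordinates this map is complex affine, and its linear part and the inverse of that linear part are $O(n)$. It preserves $J_0$ and $\omega_0$. So each estimate loses only a power of $|\log|u||$, which proves (b).

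\emph{Step 4: $\Theta$ is one-to-one.} Fix $s$ and a compact neighborhood of $D$ on which, off $D$, the map $\Theta$ is a local diffeomorphism. Choose $T$ larger than the values of $\rho$ on its boundary, uniformly in $s$. Let $W$ be the part of the punctured neighborhood where $\rho>T$. By (a), $\Theta:W\to N_T$ is proper, so it is a finite covering.

Each component of $W$ maps onto $N_T$, so it contains points arbitrarily close to $D$. Since $D$ has arbitrarily small connected punctured neighborhoods, $W$ is connected.

The group $\pi_1(N_T)$ is an extension of $\langle\gamma\rangle$ by the group $\Z^2$ of winding numbers of $(u,z)$. A loop in $W$ that follows $D$ realizes $\gamma$. In the multiplicative case the meridians of $C_0$ and $C_1$ have winding numbers $(1,0)$ and $(1,1)$. In the elliptic case we use a meridian and a loop over the unit circle in $\widetilde D$. So $\Theta$ is surjective on fundamental groups, and the covering has degree one.

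\emph{Step 5: other choices.} The generator $\gamma$ is determined, since $q^2\notin p^{\Z}$. Other frames have the form $\kappa u^0$ and $\kappa'(u^0)^nz^0$, where $\kappa,\kappa'$ are units on $S$. Here $n$ accounts for a renumbering of the chain, and $n=0$ if $d=0$. As both pairs satisfy \eqref{eq:auto}, the map $\mathsf A(u,z)=(\kappa u,\kappa'u^nz)$ commutes with $\gamma$. So it defines an automorphism of $\overline N\times S$. On the fixed lifts the logarithmic coordinates of $\Theta'$ and $\mathsf A\circ\Theta$ differ by $O(|u|)$. In cylinder charts they therefore differ by $O(|u\log|u||)$, which proves (c).
\end{proof}

\section{The Second Compactification}

\subsection{Holomorphic Coordinates on a Cylinder}

We use H\"ormander's estimate in the following form \cite[Ch.~VIII, Theorem~6.1]{Dem}. Let $\Omega$ be a nowhere vanishing holomorphic form of top degree on a Stein manifold. Let $\phi$ be smooth and strictly plurisubharmonic, and let $\beta$ be a smooth $\bar\partial$-closed $(0,1)$-form. Then there is a smooth function $v$ with $\bar\partial v=\beta$ and
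\begin{equation}\label{eq:hormander}
\int|v|^2e^{-\phi}|\Omega|^2\le\int|\beta|^2_{i\partial\bar\partial\phi}\,e^{-\phi}|\Omega|^2,
\end{equation}
provided that the right side is finite.

\begin{lemma}\label{lem:cyl}
Let $J$ be an integrable complex structure on
\[
\{y\in\C^k:|y|<2\}\times\{\zeta\in\C/2\pi i\Z:\ t=\operatorname{Re}\zeta>T\}.
\]
Suppose that $J-J_0$ and each of its derivatives are $O(e^{-2c\sqrt t})$. Suppose also that there is a $J$-holomorphic form $\Omega$ of top degree such that $|\Omega|^2$ is comparable to Lebesgue measure. Then on $\{|y|<1/2,\ t>T'\}$, for some $T'$, there are $J$-holomorphic maps $y'$ to $\C^k$ and $\zeta'$ to $\C/2\pi i\Z$ such that $y'-y$, $\zeta'-\zeta$ and their first derivatives are $O(e^{-c\sqrt t})$. If a coordinate $y_j$ is already $J$-holomorphic, we may take $y_j'=y_j$.
\end{lemma}

\begin{proof}
Let $T_1$ be large, and let $f(t)$ be one of the functions $T_1/t$, $\ t+T_1/t$, $\ -2c\sqrt t$. For $t\ge T_1$ we have $f''\ge t^{-3}$, and $f'$ and $f''$ are bounded independently of $T_1$. The Levi form of $|y|^2+f(t)$ for $J_0$ is $|dy|^2+\frac14f''|d\zeta|^2$. Its Levi form for $J$ differs from this by $O(e^{-2c\sqrt t})$. So for large $T_1$ the latter is at least $t^{-3}/8$ times the Euclidean metric on $t\ge T_1$.

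Put $\mu=|y|^2+T_1/t$ and $G=\{\mu<1\}$. The function $t+\mu-\log(1-\mu)$ is a strictly plurisubharmonic exhaustion of $G$, so $G$ is Stein for $J$. It contains $\{|y|<3/4,\ t>3T_1\}$.

Let $\beta$ be one of the forms $\bar\partial_Jy_j$ or $\bar\partial_J\zeta$. It is single-valued and $\bar\partial_J$-closed, and it is $O(e^{-2c\sqrt t})$ with its derivatives. Take $\phi=|y|^2-2c\sqrt t$. The right side of \eqref{eq:hormander} on $G$ is at most
\[
C\int_{T_1}^\infty t^3e^{-4c\sqrt t}\,e^{2c\sqrt t}\,dt<\infty .
\]
We obtain $v$ with $\bar\partial_Jv=\beta$ and $\int_G|v|^2e^{2c\sqrt t}<\infty$.

The operator $\bar\partial_J$ on functions is uniformly elliptic, and its coefficients have bounded derivatives. On concentric balls $B'\subset B$ of radii $1/8$ and $1/4$, centered at a point with $|y|<1/2$ and $t>3T_1+1$, the interior estimate gives
\[
\|v\|_{C^1(B')}\le C\bigl(\|v\|_{L^2(B)}+\|\beta\|_{C^1(B)}\bigr)=O(e^{-c\sqrt t}).
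\]
Subtracting $v$ from $y_j$ or from $\zeta$ gives the required maps.
\end{proof}

\subsection{Adding the Elliptic Curve}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(i), (iii) and (iv)]
First let $S$ be a small ball. Glue $\mathcal U$ to $(N_T\cup E)\times S$ along $\Theta$. This gives a topological manifold $\mathcal Y=\mathcal U\sqcup(E\times S)$ that is proper over $S$.

Consider a cylinder chart, and let $y$ be a suitable rescaling of $(\xi,s)$. By Proposition~\ref{prop:end}(b), Lemma~\ref{lem:cyl} applies with $\Omega=\omega\wedge ds_1\wedge ds_2\wedge\cdots$. We obtain holomorphic maps $y'=(\xi',s)$ and $\zeta'$, and we put $w'=e^{-\zeta'}$.

For large $T'$, the map $(y,\zeta)\mapsto(y',\zeta')$ lifts to the convex set $\{|y|<1/2,\ \operatorname{Re}\zeta>T'\}$ as the identity plus a $2\pi i$-periodic map with Lipschitz constant less than $1/2$. So it is injective, also modulo $2\pi i$, and it is a local biholomorphism for $J$. Moreover
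\begin{equation}\label{eq:limits}
\xi'-\xi\to0,\qquad w'/w\to1\qquad\text{as }w\to0 .
\end{equation}
Hence $(y',w')$ extends to $w=0$ as a continuous injective map. By invariance of domain it is a homeomorphism onto an open set, and $E\times S$ is given by $w'=0$.

We take these maps as charts, together with the charts of $\mathcal U$. The transition maps are continuous, and they are holomorphic off $w'=0$. By Riemann's extension theorem they are holomorphic. So $\mathcal Y$ is a complex manifold and $\mathcal Y\to S$ is a proper submersion.

By \eqref{eq:limits}, the boundary of each fiber $Y$ is the curve $E$ with its original complex structure, and its normal bundle is $\overline N$. Thus $E^2=d$. By Proposition~\ref{prop:end}(b) and Lemma~\ref{lem:cyl},
\[
\omega=g\,\frac{dw'}{w'}\wedge d\xi',\qquad g\to\frac{\epsilon}{2\pi i}\quad\text{as }w'\to0 .
\]
So $g$ extends holomorphically. The form $\omega$ has a simple pole along $E$ with $2\pi i\Res\omega=\pm du/u$, and $K_Y=-E$. In particular all plurigenera of $Y$ vanish. Also $b_1(Y)\le b_1(U)=0$. By the Enriques--Kodaira classification, $Y$ is projective and rational. This proves (i).

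By Proposition~\ref{prop:end}(c), the identity of $\mathcal U$ extends to a homeomorphism between the spaces $\mathcal Y$ obtained from any two sets of choices. By Riemann's theorem this homeomorphism is biholomorphic. So $\mathcal Y$ is canonical, and the local constructions glue over an arbitrary base. An isomorphism of triples $(X,D,\omega)$ carries one set of choices to another, so it extends. This proves (iv).

Finally, $|w'|$ is comparable to $e^{-\rho}$. So a holomorphic function $F$ on $U$ is meromorphic on $Y$, that is, regular on $Y\setminus E$, if and only if $\log|F|\le C\rho$ near infinity. Proposition~\ref{prop:end}(a) now gives (iii).
\end{proof}

\subsection{Matching the Periods}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(ii)]
Apply Section~\ref{sub:period} to $(Y,E)$. The open surface and the form are the same as for $(X,D)$, and $2\pi i\Res\omega=\pm du/u$. So $\chi_Y$ is induced by $\Pi$.

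The tubes around $E$ lie in $\mathcal R$, and their periods form the lattice $2\pi i\Z+\Z\log q$. By \eqref{eq:radical},
\begin{equation}\label{eq:kernel}
\ker\bigl(H_2(U,\Z)\to E^\perp\bigr)=\{c\in\mathcal R:\ \Pi(c)\in q^{\Z}\}.
\end{equation}

In the multiplicative case this kernel is all of $\mathcal R$. Therefore
\[
E^\perp\cong H_2(U,\Z)/\mathcal R\cong Q/\Z\delta
\]
isometrically, and $\chi_Y=\chi\bmod q^{\Z}$. The class $-K_Y=E$ is nef with square $d>0$, so $Y$ is a weak del Pezzo surface of degree $d$.

In the elliptic case $E^2=0$, so $Y$ is an elliptic Sakai surface. To find its step, write
\[
\omega_0=\frac{\epsilon}{2\pi i}\frac{du}{u}\wedge\frac{dz}{z}=\frac{\epsilon}{2\pi i}\frac{dw}{w}\wedge\frac{du}{u}.
\]
The normal and tangential coordinates are $(u,z)$ along $D$ and $(w,u)$ along $E$. The map $\gamma$ multiplies them by $(q,p)$ and by $(p^{-1},q)$, respectively. Since the step of $X$ is $q$, the step of $Y$ is $p^{-1}$.
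\end{proof}

\section{Integration of the Discrete Painlev\'e Dynamics}

\subsection{The Model Family}\label{sub:model-family}

Consider a marked family. For each $s$ choose $c_i\in H_2(U_s,\Z)$ lying over $\alpha_i$ with $\Pi(c_i)=a_i(s)$, and let $\beta_i$ be its image in $\Pic Y_s$. By \eqref{eq:kernel}, the class $\beta_i$ does not depend on the choice of $c_i$. It is locally constant in $s$, because the ratio $\Pi(c_i)/a_i$ stays in the discrete set $p^{\Z}$ under parallel transport. We have
\begin{equation}\label{eq:beta}
\chi_Y(\beta_i)=a_i\bmod q^{\Z}.
\end{equation}
The $c_i$ and $\mathcal R$ generate $H_2(U_s,\Z)$. So the $\beta_i$ form a basis of $E^\perp$ if $d\ge1$, and they do so together with $[E]$ if $d=0$.

\begin{lemma}\label{lem:trivial}
The local system $\Pic Y_s$ is constant, and every translation acts on it as the identity.
\end{lemma}

\begin{proof}
Let $\Phi:X_s\to X_{s'}$ be a translation. It extends to $Y_s\to Y_{s'}$ by Theorem~\ref{thm:main}(iv). The class $\Phi_*c_i(s)-c_i(s')$ lies over $-n_i\delta$, so it belongs to $\mathcal R$, and $\Pi$ takes the value $q^{-n_i}$ on it. By \eqref{eq:kernel}, $\Phi_*\beta_i=\beta_i$.

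Thus both monodromy and translations fix $[E]$ and act trivially on $E^\perp$. An isometry with this property is the identity. This is clear if $d\ge1$. If $d=0$, it sends a class $x$ to $x+m[E]$ for some $m$, and comparing squares gives $m=0$ whenever $x\cdot E\ne0$.
\end{proof}

A \emph{numerical basis} is an orthogonal basis $h,e_1,\dots,e_{9-d}$ of $\Pic Y$ with
\[
h^2=1,\qquad e_i^2=-1,\qquad [E]=3h-\sum e_i .
\]
It is \emph{geometric} if it consists of the line class and the total exceptional classes of an iterated blowup $Y\to\PP^2$. Outside the quadric type, $Y$ has a geometric basis; see \cite[Ch.~8]{Dol} for $d\ge1$ and \cite{Sak} for $d=0$.

\begin{lemma}\label{lem:geometric}
If $Y\setminus E$ contains no compact curve, then every numerical basis is geometric.
\end{lemma}

\begin{proof}
By Riemann--Roch each $e_i$ is effective. The only curve that can be orthogonal to $E$ is $E$ itself, when $d=0$. Since $e_i\cdot E=1$, we have $e_i=C+kE$, where $C$ is irreducible, $C\cdot E=1$, and $k=0$ unless $d=0$. Adjunction gives $C^2\ge-1$, and so $e_i^2=-1$ forces $k=0$. The $e_i$ are therefore disjoint $(-1)$-curves, and contracting them gives $\PP^2$.
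\end{proof}

Fix a numerical basis, with $d\le8$. The classes $e_i-e_1$ and $h-3e_1$ lie in $E^\perp$. By \eqref{eq:beta}, their periods
\[
P_i=\chi_Y(e_i-e_1),\qquad H=\chi_Y(h-3e_1)
\]
are monomials in $a_1,\dots,a_r$ and $p$. So they define morphisms $E^r\to E$.

Let $o$ be the origin of $E=\C^*/q^{\Z}$. Embed $E\times E^r$ in a $\PP^2$-bundle over $E^r$ by the complete linear systems $|2o+H|$. Blow up the sections $P_1=o,P_2,\dots,P_{9-d}$ in this order, each on the strict transform of $E\times E^r$. The result is the smooth projective family $\mathcal M\to E^r$.

\begin{proof}[Proof of Theorem~\ref{thm:RH}]
Choose a geometric basis of $Y_{s_0}$, and let $S'$ be the set of parameters at which it is geometric. Exceptional curves persist under small deformations and can be contracted in families. So $S'$ is open, and the blowdown $Y_s\to\PP^2$ depends holomorphically on $s\in S'$. By Lemmas~\ref{lem:trivial} and \ref{lem:geometric}, the set $S'$ is stable under translations and contains all unnodal parameters.

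For $s\in S'$ the class $e_1$ has degree one on the boundary curve $E_s$, so it determines a point of $E_s$. Integrating $2\pi i\Res\omega$ from this point and exponentiating gives an isomorphism $\iota_s:E_s\to E$. By Theorem~\ref{thm:main}(ii), it carries $h|_{E_s}$ to the class of $2o+H$ and $e_i|_{E_s}$ to $P_i$.

The blowdown maps $E_s$ isomorphically onto a plane cubic, embedded by the complete linear system of $h|_{E_s}$. The centers of the blowups are the points $e_i|_{E_s}$ on its strict transforms. Hence $\iota_s$ extends to a unique isomorphism $Y_s\to M_{a(s)}$ that respects the bases, and this isomorphism is holomorphic in $s$. We define $\RH$ as its restriction to $U_s$.

Let $\Phi:X_s\to X_{s'}$ be a translation. Then $a(s')=a(s)$ in $E^r$. The extension of $\Phi$ to $Y_s$ preserves $\omega$, and it preserves the basis by Lemma~\ref{lem:trivial}. So $\iota_{s'}\circ\Phi=\iota_s$ on $E_s$, and uniqueness gives $\RH\circ\Phi=\RH$.
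\end{proof}

\begin{remark}\label{rem:quadric}
For the quadric type, an unnodal $Y_s$ is $\PP^1\times\PP^1$, with rulings labeled so that $\beta_1=h_2-h_1$. Take as origin one of the four points $o$ with $2o\sim h_1|_{E_s}$. Take as model the embedding of $E$ in $\PP^1\times\PP^1$ by $|2o|$ and $|o+a_1|$. The same proof gives the map $\RH$. It is now well defined, and invariant under translations, up to the action of the two-torsion group of $E$ on the model.
\end{remark}

\subsection{The Equation $q$-P$(E_7^{(1)}/A_1^{(1)})$}\label{sub:E7}

We use the standard form from \cite{DK,KNY}. The surface $X$ is the blowup of $\PP^1\times\PP^1$ at the points $(\nu_i,1/\nu_i)$ for $1\le i\le4$ and $(\kappa_1/\nu_k,\nu_k/\kappa_2)$ for $5\le k\le8$. The step is $q=\kappa_1^2\kappa_2^2/(\nu_1\cdots\nu_8)$, and the equation is the translation $(\kappa_1,\kappa_2)\mapsto(\kappa_1/q,\,q\kappa_2)$.

We need the following standard consequence of Riemann--Roch. On a weak del Pezzo surface, a root $\alpha\in E^\perp$ has trivial period if and only if $\alpha$ or $-\alpha$ is effective. Hence $Y$ is a del Pezzo surface if and only if no root has trivial period.

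\begin{corollary}
Suppose that none of the numbers
\[
\frac{\kappa_1}{\kappa_2},\quad\frac{\nu_i}{\nu_j},\quad\frac{\nu_k}{\nu_l},\quad\frac{\kappa_1}{\nu_i\nu_k},\quad\frac{\kappa_2}{\nu_i\nu_k},\quad\frac{\kappa_1\kappa_2}{\nu_i\nu_j\nu_k\nu_l}
\qquad(i,j\le4<k,l;\ \ i\neq j,\ k\neq l)
\]
lies in $q^{\Z}$. Embed $E$ as a plane cubic on which three points are collinear exactly when their product is $\kappa_1/(\kappa_2\nu_1\nu_2\nu_3)$. Then $Y$ is the blowup of the plane at the seven points
\begin{equation}\label{eq:seven}
\frac1{\nu_3},\ \frac1{\nu_2},\ \frac1{\nu_1},\ \frac{\nu_5}{\kappa_2},\ \frac{\nu_6}{\kappa_2},\ \frac{\nu_7}{\kappa_2},\ \frac{\nu_8}{\kappa_2}\ \in\ \C^*/q^{\Z},
\end{equation}
and the equation $q$-P$(E_7^{(1)}/A_1^{(1)})$ acts on this surface as the identity.
\end{corollary}

\begin{proof}
Up to inversion and powers of $q$, the listed numbers are the periods of the $126$ roots of $Q/\Z\delta\cong E_7$. So $X$ is unnodal.

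In the labeling of \cite{DK}, the classes $\alpha_0,\alpha_2,\dots,\alpha_7$ give a system of simple roots of $Q/\Z\delta$, with root variables
\[
a_0=\frac{\kappa_1}{\kappa_2},\qquad (a_2,\dots,a_7)=\Bigl(\frac{\nu_2}{\nu_3},\ \frac{\nu_1}{\nu_2},\ \frac{\kappa_2}{\nu_1\nu_5},\ \frac{\nu_5}{\nu_6},\ \frac{\nu_6}{\nu_7},\ \frac{\nu_7}{\nu_8}\Bigr).
\]
The Weyl group acts transitively on simple systems. So there is a numerical basis with $\beta_0=h-e_1-e_2-e_3$ and $\beta_{i+1}=e_i-e_{i+1}$ for $1\le i\le6$.

The ratios of consecutive points in \eqref{eq:seven} are $a_2,\dots,a_7$. The collinearity constant divided by the product of the first three points is $a_0$. So the stated configuration is the one of Section~\ref{sub:model-family}, moved along $E$ by the constant $1/\nu_3$. Theorem~\ref{thm:RH} completes the proof.
\end{proof}

\subsection{Comparison with Birkhoff's Connection Matrix}\label{sub:birkhoff}

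Let $X$ be multiplicative, and let $A(x)=A_0+\dots+A_nx^n$ be a matrix polynomial whose coefficients are rational functions on $X$. We say that $A$ is of \emph{Birkhoff type} if
\[
A_0=G_0\Lambda_0G_0^{-1},\qquad A_n=G_\infty\Lambda_\infty G_\infty^{-1},
\]
where $G_0,G_\infty$ are rational on $X$, and $\Lambda_0,\Lambda_\infty$ are constant invertible diagonal matrices, neither of which has two entries with ratio in $q^{\Z\setminus\{0\}}$. The local solutions $\Psi_0=G_0+O(x)$ and $\Psi_\infty=G_\infty+O(1/x)$ are defined by
\begin{equation}\label{eq:local}
\Psi_0(qx)\Lambda_0=A(x)\Psi_0(x),\qquad x^n\Psi_\infty(qx)\Lambda_\infty=A(x)\Psi_\infty(x).
\end{equation}
The connection matrix $\mathsf P=\Psi_0^{-1}\Psi_\infty$ is holomorphic in $x\in\C^*$.

\begin{proposition}
Let $F$ be a polynomial in the entries of $\mathsf P(x_1),\dots,\mathsf P(x_k)$, for fixed $x_i\in\C^*$. If $F$ extends to a holomorphic function on $U$, then $F$ is a regular function on $Y\setminus E$.
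\end{proposition}

\begin{proof}
At a given point of $X$, let $m\ge2$ bound the norms of all $A_i$, $G_0^{\pm1}$ and $G_\infty^{\pm1}$. The constants below do not depend on the point.

After conjugation by $G_0$ or $G_\infty$, the recursions for the coefficients of $\Psi_0$ and $\Psi_\infty$ involve only division by the numbers $q^{\pm j}\lambda-\lambda'$, where $j\ge1$ and $\lambda,\lambda'$ are entries of the same $\Lambda$. These numbers are bounded away from zero, so the $j$-th coefficients are at most $m^{Cj+1}$. Hence $\|\Psi_0^{-1}\|\le2m$ for $|x|\le m^{-C'}$, and $\|\Psi_\infty\|\le2m$ for $|x|\ge m^{C'}$.

We reach a fixed $x_i$ from these regions by $O(\log m)$ applications of \eqref{eq:local}. For $\Psi_0^{-1}$ and $\Psi_\infty$ this requires no inversion of $A$, and each step multiplies the norm by at most $Cm$. Therefore $\log|F|\le C\log^2m$.

Let $\sigma'$ define a divisor on $X$ that contains all the poles of the matrices above. Then $\log|F|\le C(1+\log^2\|\sigma'\|)$. Now apply the sub-mean inequality for $\log|F|$ on a polydisc in $U$ whose radius $\varepsilon$ is a small fixed multiple of the value of $\|\sigma\|$ at its center. By Weierstrass preparation, $\sigma'$ is locally a unit times a monic polynomial in one coordinate. So the mean of $\log^2\|\sigma'\|$ over the polydisc is $O(1+\log^2\varepsilon)$. Thus $\log|F|\le C(1+\log^2\|\sigma\|)$, and Theorem~\ref{thm:main}(iii) applies.
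\end{proof}

In particular, if finitely many such invariants separate the points of a dense open subset of $U$, then they define a birational morphism from $Y\setminus E$ onto its image.

\section{Modular Symmetry and the Oka Property}

We need the classical Torelli theorem for del Pezzo pairs, and include its short proof.

\begin{lemma}\label{lem:torelli}
Let $E\subset Y$ and $E'\subset Y'$ be smooth anticanonical curves on del Pezzo surfaces. Suppose that an isometry $E^\perp\to E'^\perp$ and an isomorphism $\Pic^0E\to\Pic^0E'$ intertwine the period maps. Then $(Y,E)\cong(Y',E')$.
\end{lemma}

\begin{proof}
The lattice $E^\perp$ determines the type of $Y$. For $\PP^2$ the pair is determined by $E$ and a class of degree three. For $\PP^1\times\PP^1$ it is determined by $E$ and two classes of degree two with given difference. In both cases all choices are related by translations of $E$.

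In the remaining cases the isometry or its negative extends to an isometry of the Picard lattices that takes $[E]$ to $[E']$. For $d=8$ this holds because $E^\perp$ has rank one. For $d\le7$ it holds because the discriminant group is $\Z/d$, whose only square roots of $1$ are $\pm1$. We may change the signs of both given maps, so we assume that the isometry extends.

By Lemma~\ref{lem:geometric} the extension takes a geometric basis to a geometric basis. The two bases have the same periods $P_i$ and $H$. So both pairs are isomorphic to the same blowup of the plane, as in Section~\ref{sub:model-family}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:modular}]
In additive coordinates, $x\mapsto x/(m\tau+n)$ is an isomorphism $\C^*/q^{\Z}\to\C^*/q'^{\Z}$ that takes $a_j$ to $a_j'$. Theorem~\ref{thm:main}(ii) and Lemma~\ref{lem:torelli} give $U=Y\setminus E\cong Y'\setminus E'=U'$.
\end{proof}

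\begin{proof}[Proof of Corollary~\ref{cor:oka}]
Let $(Y',E')$ be a del Pezzo pair, and write $E'\cong\C^*/q^{\Z}$ with $|q|<1$. Choose the multiplicative type with $Q/\Z\delta\cong E'^\perp$. Lift the period map of $Y'$ to a homomorphism $\chi:Q\to\C^*$ with $\chi(\delta)=q$. Every such homomorphism is the period map of a Sakai surface $X$ of the chosen type \cite{Sak,Fri}.

No root has trivial period on $Y'$, so the same holds on the surface $Y$ attached to $X$. Thus $Y$ is a del Pezzo surface and $X$ is unnodal. By Lemma~\ref{lem:torelli}, $Y'\setminus E'\cong U$.

It remains to show that $U$ is Oka. By \cite[Proposition~1.3]{GHK}, after blowups at nodes of $D$, which do not change $U$, the surface $X$ is obtained from a toric surface by blowing up smooth points of the toric boundary. The curve $D$ becomes the strict transform of that boundary. None of these points are infinitely near, since $U$ contains no compact curve. Hence $U$ is the disjoint union of a torus $\mathbb T=(\C^*)^2$ and $12-d$ closed curves $L_i\cong\C$, one for each point.

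Fix $i$, and choose coordinates $(x,y)$ on $\mathbb T$ in which the $i$-th point is $(0,1)$. With $y=1+xx'$ we get
\[
\mathbb T\cup L_i=\{(x,x')\in\C^2:\ 1+xx'\ne0\}.
\]
On this surface the vector fields $(1+xx')\partial_x$ and $(1+xx')\partial_{x'}$ are complete and span every tangent space. So it is elliptic in the sense of Gromov, and therefore Oka \cite{FL}.

The sets $\mathbb T\cup L_i$ cover $U$, and their complements are closed analytic subsets. Kusakabe's localization theorem \cite{Kus} states that a complex manifold covered by such open Oka subsets is Oka.
\end{proof}

\begin{thebibliography}{HSVZ}

\bibitem[AD]{AD} A.~Abasheva and R.~D\'eev, \emph{Complex surfaces with many algebraic structures}, Int. Math. Res. Not. (2024).

\bibitem[BL]{BL} G.~Buzzard and S.~Lu, \emph{Algebraic surfaces holomorphically dominable by $\C^2$}, Invent. Math. \textbf{139} (2000).

\bibitem[Boa]{Boa} P.~Boalch, \emph{Quivers and difference Painlev\'e equations}, Groups and Symmetries, CRM Proc. Lecture Notes \textbf{47}, 2009.

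\bibitem[CJL]{CJL} T.~Collins, A.~Jacob and Y.-S.~Lin, \emph{Special Lagrangian submanifolds of log Calabi--Yau manifolds}, Duke Math. J. \textbf{170} (2021).

\bibitem[CMR]{CMR} L.~Chekhov, M.~Mazzocco and V.~Rubtsov, \emph{Quantised Painlev\'e monodromy manifolds, Sklyanin and Calabi--Yau algebras}, Adv. Math. \textbf{376} (2021).

\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, Universit\'e de Grenoble, 2012.

\bibitem[DK]{DK} A.~Dzhamay and A.~Knizel, \emph{$q$-Racah ensemble and $q$-P$(E_7^{(1)}/A_1^{(1)})$ discrete Painlev\'e equation}, arXiv:1903.06159.

\bibitem[Dol]{Dol} I.~Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge University Press, 2012.

\bibitem[FL]{FL} F.~Forstneri\v c and F.~L\'arusson, \emph{Survey of Oka theory}, New York J. Math. \textbf{17a} (2011).

\bibitem[Fri]{Fri} R.~Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

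\bibitem[GHK]{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem[HHN]{HHN} M.~Haskins, H.-J.~Hein and J.~Nordstr\"om, \emph{Asymptotically cylindrical Calabi--Yau manifolds}, J. Differential Geom. \textbf{101} (2015).

\bibitem[HSVZ]{HSVZ} H.-J.~Hein, S.~Sun, J.~Viaclovsky and R.~Zhang, \emph{Asymptotically Calabi metrics and weak Fano manifolds}, arXiv:2111.09287.

\bibitem[Ino]{Ino} M.~Inoue, \emph{New surfaces with no meromorphic functions}, Proc. Internat. Congress Math. (Vancouver, 1974).

\bibitem[JR1]{JR1} N.~Joshi and P.~Roffelsen, \emph{On the Riemann--Hilbert problem for a $q$-difference Painlev\'e equation}, Comm. Math. Phys. \textbf{384} (2021).

\bibitem[JR2]{JR2} N.~Joshi and P.~Roffelsen, \emph{On the monodromy manifold of $q$-Painlev\'e VI and its Riemann--Hilbert problem}, Comm. Math. Phys. \textbf{404} (2023).

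\bibitem[KNY]{KNY} K.~Kajiwara, M.~Noumi and Y.~Yamada, \emph{Geometric aspects of Painlev\'e equations}, J. Phys. A \textbf{50} (2017).

\bibitem[Koi]{Koi} T.~Koike, \emph{Ueda theory for compact curves with nodes}, Indiana Univ. Math. J. \textbf{66} (2017).

\bibitem[Kus]{Kus} Y.~Kusakabe, \emph{Elliptic characterization and localization of Oka manifolds}, Indiana Univ. Math. J. \textbf{70} (2021).

\bibitem[MNR]{MNR} M.~Mazzocco, A.~Nefedova and V.~Rubtsov, \emph{The monodromy manifold of the difference Painlev\'e equation of type $A_2^{(1)*}$}, arXiv:2611.37260.

\bibitem[ORS]{ORS} Y.~Ohyama, J.-P.~Ramis and J.~Sauloy, \emph{The space of monodromy data for the Jimbo--Sakai family of $q$-difference equations}, Ann. Fac. Sci. Toulouse Math. \textbf{29} (2020).

\bibitem[PS]{PS} M.~van der Put and M.-H.~Saito, \emph{Moduli spaces for linear differential equations and the Painlev\'e equations}, Ann. Inst. Fourier \textbf{59} (2009).

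\bibitem[Rai]{Rai} E.~Rains, \emph{An isomonodromy interpretation of the hypergeometric solution of the elliptic Painlev\'e equation (and generalizations)}, SIGMA \textbf{7} (2011), 088.

\bibitem[Sak]{Sak} H.~Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. \textbf{220} (2001).

\bibitem[Ued]{Ued} T.~Ueda, \emph{Neighborhood of a rational curve with a node}, Publ. Res. Inst. Math. Sci. \textbf{27} (1991).

\end{thebibliography}

\end{document}
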